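# Congestion Plus Dilation Without Buffers: Approximating Optimal Multiagent Path Finding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimizing the makespan in multiagent path finding with swaps is NP-hard on trees and on planar graphs of bounded degree. We give a constant-factor approximation on all bounded-degree graphs and on all graphs that exclude a fixed minor, and an O(log log n)-approximation on all graphs. The number of agents is arbitrary, and every vertex may be occupied. These results follow from a version of the Leighton–Maggs–Rao theorem in which each vertex holds only one agent. We also obtain constant-factor approximations for parallel token swapping on trees, for swap-free path finding on a broad class of grid maps with obstacles, and for the routing number of every graph.

## 1. Introduction

An instance of multiagent path finding (MAPF) consists of a connected n-vertex graph G and a set of agents with distinct starts and distinct targets. In each time step, every agent waits or moves to a neighbour. No two agents may occupy the same vertex. Unless stated otherwise, two agents may swap along an edge, as in the problem MAPFS of Fioravantes et al. [8]. Let OPT be the minimum number of steps, or *makespan*. We assume OPT ≥ 1.

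A *step* is a permutation of V(G) that sends each vertex to itself or to a neighbour. It is a *matching step* if it consists of disjoint transpositions. Write ‖π‖ for the least number of steps whose product is π. *Parallel token swapping* asks for the least number of matching steps whose product is π. The maximum of this number over π is the *routing number* rt(G).

### Previous results

**Hardness.** Deciding whether OPT ≤ 3 is NP-hard [16], even on planar graphs of maximum degree 4 [8]. So no ratio below 4/3 is possible on these graphs unless P = NP. The problem is also NP-hard on trees [1]. The authors of [8] conclude that their hardness results support the field's reliance on heuristics. This leaves open whether provably near-optimal schedules can be found efficiently.

**Approximation.** A makespan of 3n always suffices [2], which gives ratio O(n). Demaine et al. [5] obtained a constant ratio on rectangular grids without obstacles. For parallel token swapping, constant ratios are known on paths [12], and on cycles, subdivided stars and grids of bounded height [3]. Fekete et al. [7] and McManamon and Yu [17] prove worst-case makespan bounds for swap-free motion on polyominoes and on several graph classes. I know of no earlier polylogarithmic ratio for general graphs, planar graphs or trees.

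**Routing numbers.** For regular graphs with normalized spectral gap γ, Alon, Chung and Graham [2] proved rt(G) = O(γ⁻² log² n). Nenadov [19] proved rt(G) = O(log n) for sufficiently strong spectral expanders.

**Packet routing.** Leighton, Maggs and Rao [14] route packets in time O(congestion + dilation). Srinivasan and Teo [21] derived a constant-factor approximation from this theorem. In that model, and in hot-potato routing [4], a vertex can hold several packets and delivered packets disappear. Agents block vertices at all times, so these results do not apply to MAPF.

### New results

Choose a path from start to target for each agent. The paths have *load* at most T if each has at most T vertices and each vertex lies on at most T of them. Shortcutting the trajectories of an optimal schedule gives load at most OPT + 1. Our main theorem is a converse.

**Theorem 1.** Let G have maximum degree Δ. Given paths of load T, one can compute in expected polynomial time a schedule of makespan

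- **(a)** O(T), if G excludes a fixed minor (the constant depends on the minor);
- **(b)** O(T log(2 min{Δ, T})), on every graph;
- **(c)** O(T log log n), on every graph.

**Theorem 2.** On every graph, an involution of V(G) that has paths of load T is a product of O(T) matching steps. They can be found in expected polynomial time.

**Corollary 3.** Minimum-makespan MAPF has a randomized O(log log n)-approximation. It has a constant-factor approximation in each of the following cases:

- G has bounded degree;
- G excludes a fixed minor, for example G is planar or has bounded treewidth;
- G is arbitrary, and no agent's target is another agent's start.

Parallel token swapping on trees also has a constant-factor approximation.

**Corollary 4.** MAPF *without swaps* has a constant-factor approximation on 3-connected planar cubic graphs. The same holds on every polyomino, with or without holes, in which any two adjacent cells lie in the union of two distinct overlapping 2×2 squares of the polyomino.

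For the last result, choose a random u–v path Q_uv for each ordered pair of vertices. Let Φ(G) be the least integer T for which this can be done using paths of at most T vertices, with (1/n) Σ_{u,v} Pr[x ∈ Q_uv] ≤ T for every vertex x. Linear programming computes Φ(G).

**Corollary 5.** Every connected graph with n ≥ 2 has rt(G) = Θ(Φ(G)). If G is d-regular with second eigenvalue (1−γ)d, then rt(G) = O(γ⁻¹ log n).

The constants are large. I do not obtain a constant ratio on all graphs, or any ratio for swap-free MAPF on general graphs. Theorem 1 is false if only matching steps are allowed: rotating an n-cycle by one position has load 2 but needs n−1 matching steps [3]. The running time in Theorem 1(c) uses the recent algorithm of [6]. The existence statement needs only [13].

### Outline

We give the paths a timetable in which O(1) agents pass each vertex at a time. These agents displace others, and undoing the displacement could be as hard as the original problem. We therefore also make the traffic on every edge nearly steady in time. Steady traffic is a circulation, so it can be carried by rotating cycles. Short-term deviations are absorbed by tokens that cross an edge and come back. The remaining deviations form a new instance of half the load, and we recurse.

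This works when every edge has some storage of its own, as in a sparse graph. General graphs are reduced to sparse ones. Carrying circulations by rotations appears in [5]. The cancellation rules of Section 5 are in the spirit of the index theory of cellular automata [10].

**Terminology.** An *arc* is a directed edge, and a *traversal* is one occurrence of an arc in a walk. A *batch* is a multiset of walks, each with at least one arc. Its *degree* is the maximum number of traversals entering or leaving one vertex, counted together. Its *length* is the maximum number of arcs in a walk. Its *size* is the larger of the two. Degree is defined in the same way for a multiset of arcs.

## 2. Two reductions

**Lemma 2.1** (as in [21]). Suppose each agent has a distribution on its paths with at most T vertices, and the expected number of paths through each vertex is at most T. Then paths of load at most 2T can be found in polynomial time.

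*Proof.* A flow LP on T layers finds such distributions with polynomial support. We use the rounding theorem of [11]. If in each column of A the positive entries sum to at most T and the negative entries sum to at least −T, then any x can be rounded coordinatewise, in polynomial time, to an integral x′ with Ax′ < Ax + T.

Use one column per path, with entry 1 in the row of each of its vertices and entry −T in the row of its agent. Then x′ selects at least one path for each agent and at most 2T paths through each vertex. ∎

**Lemma 2.2.** Given paths of load T, the agents can be moved from the set S of starts onto the set S′ of targets, in some order, in 4T steps.

*Proof.* This is a single-commodity flow problem in the time-expanded graph with unit vertex capacities [23]. So a fractional motion suffices.

For each path v₀…v_r, let d_i count the vertices among v₁,…,v_{i−1} that lie outside S. Send mass 1/(2T) along v_{i−1}v_i in each of the steps d_i+1,…,d_i+T.

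At a vertex of S, passing flow enters and leaves simultaneously. The vertex's own path starts to drain it in step 1, no later than any path ending there starts to fill it. So its mass stays in [1/2, 1], while its outflow per step is at most 1/2. At a vertex outside S, passing mass stays for one step and totals at most 1/2. Delivered mass there is also at most 1/2.

Thus in 2T steps we move feasibly from 1_S to (1_S + 1_{S′})/2. The same argument for S′, reversed in time, completes the motion. ∎

After this motion it remains to permute S′. Each agent can retrace its trajectory and then follow its given path, so this permutation has paths of load O(T). **It therefore suffices to bound ‖π‖ for a permutation π with paths of load T.**

## 3. A timetable with steady traffic

The next lemma adds a discrepancy guarantee to the method of [14]. As in Rothvoß's proof [20], we track conditional expectations through several rounds of the local lemma.

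**Lemma 3.1.** There is an absolute constant K ≥ 3 with the following property. Let P ≥ K, and take a batch of simple paths of size at most P. Suppose arc α is traversed c_α times. For each α, fix a partition of ℤ_P into intervals, called its *windows*. Then in expected polynomial time we can give each traversal an integer time so that:

1. Successive times along a path increase by 1, 2 or 3.
2. For each vertex v and residue t mod P, at most K traversals at v have time congruent to t.
3. Let N_α(I) count the traversals of α whose time mod P lies in the window I, and put p_I = |I|/P. For each v,

$$Z_v:=\sum_{\alpha\ni v}\sum_I |N_\alpha(I)-c_\alpha p_I|\ \le\ \frac{P}{100}+\sum_{\alpha\ni v}\sum_I\sqrt{c_\alpha p_I(1-p_I)}.$$

*Proof.* Let w be a large integer constant and K = w⁴. Define w₀,…,w_h by w_h = w and w_j = w_{j+1}², with h ≥ 1 maximal subject to w₁⁴ ≤ P. Then w₀² ≤ P < w₀⁴. Put δ_j = w_j^{−1/8}. For large w we have Σδ_j ≤ 1/100.

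*The random times.* Independently for each path, choose a uniform U ∈ {0,…,P−1} and fair bits ζ_{j,r}. We call U level 0 and the bits ζ_{j,·} level j. The i-th traversal of the path gets time

$$\Big\lfloor\, U+2i+\sum_{j=1}^h\frac1{w_j}\sum_{r=i}^{i+w_j^4-1}\zeta_{j,r}\Big\rfloor .$$

Property 1 holds because Σ1/w_j ≤ 1. The terms of levels j,…,h sum to a number in [0, 2w_j³].

Given all other levels, level j ≥ 1 produces any specified residue with probability at most 1/w_j. Indeed, at most w_j values of its binomial sum produce that residue, and each has probability at most w_j⁻².

Let Y_{v,t} be the count in property 2. Each time is uniform mod P, so E Y_{v,t} ≤ 1. Each N_α(I) is binomial, so E Z_v is at most the sum of square roots in property 3.

*The bad events.* We fix the levels in order. A superscript j denotes expectation conditional on levels 0,…,j, and superscript −1 denotes unconditional expectation. At level j we avoid the events

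- A_{v,t}: Y^j_{v,t} > Y^{j−1}_{v,t} + δ_j (used only for j < h);
- B_v: Z^j_v > Z^{j−1}_v + δ_j P.

Inductively, Y^{j−1}_{v,t} ≤ 2. A path has at most two traversals at v. Hence Y^j_{v,t} is a sum of independent terms in [0, 2/w_{j+1}], one per path. Also, Z^j_v depends on at most P paths, and each can change it by at most 4. The inequalities of Bernstein and McDiarmid give

$$\Pr[A_{v,t}]\le \exp(-w_j^{1/4}/10),\qquad \Pr[B_v]\le\exp(-Pw_j^{-1/4}/8).$$

*Dependencies.* We claim that an A-event shares variables with at most w_j¹⁵ other events, and a B-event with at most Pw_j¹⁵. At level 0 both counts are at most P(P+1)² ≤ w₀¹⁵.

For j ≥ 1, call a traversal at v *near* (v,t) if its time can still be congruent to t. Its final time is then certainly within 2w_j³ of t modulo P. Summing Y^{j−1} over these residues shows that at most 9w_j³ traversals are near (v,t). So A_{v,t} depends on at most 9w_j⁷ bits, while B_v depends on at most Pw_j⁴ bits. Each bit affects at most w_j⁴ traversals, and each traversal is involved in at most 5w_j³ events. The claim follows.

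*Conclusion.* Put x = w_j⁻¹⁶. For large w, an event with D neighbours has probability at most x(1−x)^D. For B-events this uses P ≥ w_j². The algorithmic local lemma [18] therefore fixes level j while avoiding all bad events. The conditional expectations are computable in polynomial time by convolution.

Property 3 follows by summing the increments. Before level h is fixed, at most 9w³ ≤ K traversals are near any (v,t). This gives property 2. ∎

## 4. Clusters and involutions

Call a graph *a-sparse* if every vertex set S spans at most a|S| edges. Fix an integer a ≥ 2·10⁵ and put

q = 10⁴, M = 7(3K+5) + 16qa.

From now on, implicit constants depend only on a. For Theorem 1(a), choose a so that all graphs without the excluded minor are a-sparse, which is possible by Mader's theorem. Everywhere else a = 2·10⁵. We may assume n ≥ M, since otherwise O(1) matching steps suffice.

We use a standard fact twice. Nonnegative integer edge weights on a bipartite graph can be changed, preserving all weighted degrees, so that their support is a forest inside the old support. To do so, repeatedly add and subtract weight alternately around a cycle.

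**Lemma 4.1.** Let π have paths of load T. Then V(G) can be partitioned into *clusters* such that:

- each cluster has between M and M + M²Δ vertices and induces a connected graph of diameter at most 3M;
- the paths enter or leave each cluster at most 6MT times;
- apart from cycles of π that can all be performed in O(1) matching steps, π moves O(T) vertices in each cluster.

*Proof.* Take a maximal family of disjoint connected M-vertex sets, called cores. Each component z of the rest has fewer than M vertices and is adjacent to a core. Weight the pair (z, core) by the number of traversals between them. All weighted degrees are at most 2MT. Let b(z) be the weighted degree of z.

We round as in [15]. Make the support a forest and root each nontrivial tree at a core. Attach z to its parent if it is a leaf, and to one of its children otherwise. If b(z) = 0, attach z to any adjacent core.

A core receives leaves of total weight at most 2MT, and at most one other z of positive weight. This proves the first two claims. It also shows that each cluster contains at most 4MT sets z with b(z) > 0. The sets with b(z) = 0 are π-invariant and have bounded size, so they can be permuted in parallel in O(1) matching steps. ∎

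Fix these clusters and contract them to obtain a simple graph H, which is a minor of G. Write |v| for the number of vertices in cluster v. All batches below are in H.

Two vertices in the same or adjacent clusters can be transposed in O(1) matching steps inside those clusters. Swap along a shortest path and back, which restores all other vertices. Consequently, a permutation that preserves every cluster and moves O(T) vertices in each takes O(T) matching steps.

The next proof uses the device of moving tokens, exchanging them, and undoing the motion, as in [2, 19].

**Lemma 4.2.** Let π be an involution that moves O(T) vertices per cluster. Suppose its transpositions between distinct clusters are joined by a batch of size O(T). Then π is a product of O(T) matching steps.

*Proof.* Transpositions inside clusters are handled as above. Choose three disjoint sets of 4K *parking vertices* in each cluster, numbered 1, 2, 3. For every transposition there is an index i such that neither endpoint lies in a set numbered i. Treat the three resulting classes in turn. We may thus assume that π fixes 4K parking vertices in each cluster.

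Shortcut the walks to paths and apply Lemma 3.1 with P = O(T). Shift the times of each path by a multiple of P so that they lie in [1, 4P].

For a transposition (x y), move the token from x along its path as follows. At the time of each traversal, exchange it with the token on an unreserved parking vertex of the next cluster. Reserve that vertex through the time of the token's next traversal, or just for the current time if there is none. All reservations in force at time t were made at times t−3,…,t, so 4K parking vertices suffice.

At most K exchanges touch a cluster at one time. They can be divided into 2K groups, each using disjoint clusters. So the whole sequence W takes O(T) matching steps.

Form W′ from W by inserting, for each (x y), the exchange (p y) just after the token from x reaches its final parking vertex p. This also takes O(T) matching steps. The prefix of W up to that moment maps x to p and fixes y. Hence W′ = Wπ, and π = W⁻¹W′. ∎

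Lemmas 4.1 and 4.2 prove **Theorem 2**.

## 5. The cost of a batch

A batch is *balanced* if equally many walks start and end at each cluster. It *fits* if at most |v| walks start at each v. Put m(v) = ⌊|v|/M⌋ ≥ 1. A batch has *width* at most b if at most b·m(v) walks start, and at most b·m(v) walks end, at each v. A batch of width at most M fits.

A permutation of V(G) *realizes* a batch if, for all distinct clusters u and v, it sends as many vertices from u to v as there are walks from u to v. A balanced batch 𝒫 that fits has a realization moving at most deg 𝒫 vertices per cluster. To obtain one, give each walk its own starting vertex, and match ends to starts within each cluster. Let **cost(𝒫)** be the least ‖π‖ among realizations that move at most deg 𝒫 vertices per cluster.

Write + for union of batches, and 𝒫⁻¹ for 𝒫 with every walk reversed.

**Lemma 5.1.** The following rules hold for balanced batches of size O(T) that fit.

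- **(R1)** If π realizes 𝒫 and moves O(T) vertices per cluster, then ‖π‖ = cost(𝒫) ± O(T).
- **(R2)** Each of cost(𝒫), cost(𝒬) and cost(𝒫+𝒬) is at most the sum of the other two plus O(T).
- **(R3)** If 𝒫′ is obtained by cutting each walk of 𝒫 into at most r pieces, then cost(𝒫′) = cost(𝒫) ± O_r(T).

*Proof.* (R1) Let π and π′ be two such realizations. There is a cluster-preserving β, supported on the union of their supports, such that πβ and π′ send each vertex into the same cluster. Then π′ = απβ with α also cluster-preserving and supported there. Both α and β take O(T) steps.

(R2) Realize 𝒫 and 𝒬 on disjoint vertex sets and use (R1).

(R3) Realize 𝒫′ by a permutation π′ such that the starting vertices x₀,…,x_j of the pieces of each walk satisfy π′(x_i) = x_{i+1} for i < j. Let κ be the product of the cycles (x₀ … x_j). Then π′κ⁻¹ realizes 𝒫. Every cycle is a product of two involutions on its own elements. Their pairs are joined by subwalks that form batches of size O(rT). Lemma 4.2 gives ‖κ‖ = O_r(T). ∎

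By (R1), shortcutting walks to paths and deleting closed walks changes the cost by O(T). By (R3), **𝒬 + 𝒬⁻¹ has cost O(T)** whenever it fits and has size O(T), since it arises by cutting closed walks in two. Here 𝒬 need not be balanced.

Call a batch *T-normal* if it is balanced and has width at most 2, degree at most T and length at most 2T. For a subgraph J of H, let **F_J(T)** be the maximum cost of a T-normal batch in J.

**Lemma 5.2.**

1. Any batch of degree at most T can be cut into walks of length at most 2T, with at most one cut at each cluster.
2. A balanced batch in J that fits, with degree at most T and length at most rT, has cost at most F_J(T) + O_r(T).
3. F_H(T) is bounded by a function of T and a alone.

*Proof.* (1) Divide the interior vertex occurrences of each walk into consecutive blocks of T, ignoring the remainder. Each cluster occurs at most T times in total. By Hall's theorem, the blocks have distinct representatives. Cut at these.

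(2) Link the walks into cyclic sequences. Divide each sequence into groups of 2M consecutive walks, ignoring the remainder. At most |v| ≤ 2M·m(v) walks start at v. By Hall's theorem we can select one walk per group so that at most m(v) selected walks start at v.

Concatenate from each selected walk up to the next one. A sequence with no full group becomes a closed walk, which we delete. Each new walk consists of at most 6M old ones, and the new width is at most 1. Now cut as in (1) to get a T-normal batch. By (R3), both changes cost O_r(T).

(3) We use induction on T. For T = 1 the batch is empty. Otherwise its traversals form a digraph in which each vertex has equal in-degree and out-degree. Pad it with loops up to its maximum out-degree and apply König's theorem. This gives disjoint directed cycles covering all vertices of maximum degree.

Cut the arcs of these cycles out of their walks. The width is then at most 4, and (R3) applies with r = 2T. The remaining batch has degree at most T−1, so (2) and induction bound its cost.

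The cycles have cost O(1). A cycle of length two is realized by one swap. A longer cycle lifts to a simple cycle of G, using a shortest path inside each cluster, and we rotate it once. Finish with (R2). ∎

The permutation in Lemma 4.1 realizes the projection of its paths to H. So

$$\|\pi\|\le F_H(6MT)+O(T),\tag{1}$$

and it remains to bound F_H.

### Periodic motion

Let 𝒫 be T-normal. A *timetable of period p* assigns integer times to its traversals. Times must be nondecreasing along each walk, with the first and last at most 3p apart. We *run* every walk repeatedly, with its times shifted by each multiple of p. We require that, after any time step, at most 3K runs that have begun but not finished stand at any one cluster. Lemma 3.1 gives a timetable of period P.

At each cluster, pair the walks that end there with the walks that start there. The runs are performed by *travellers*. A traveller that finishes a run at time τ next takes the unique run of the paired walk that begins in [τ+p, τ+2p).

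At most two travellers wait for each pair. So the number μ_t(v) of travellers at v after time t is periodic in t and satisfies

$$\mu_t(v)\le(3K+4)\,m(v).\tag{2}$$

Let 𝒜_I be the batch of the travellers' walks during a time interval I. Write 𝒜_t for a single time, and put 𝒜 = 𝒜_{[1,p]}. Then 𝒜 is exactly 𝒫 with each walk cut into at most four pieces. Hence

$$\operatorname{cost}(\mathcal P)\le\operatorname{cost}(\mathcal A)+O(T).\tag{3}$$

The traversal counts c_α of 𝒫 form a circulation. We will compare the travellers' traffic with a steady version of it.

**Lemma 5.3.** Let P ≥ 2T be a power of two. There are nonnegative integer circulations z(1),…,z(P) with sum c, each of maximum out-degree at most 1, with the following property. For every dyadic interval I ⊆ [1,P], the sum z(I) = Σ_{t∈I} z(t) satisfies |z_α(I) − c_α|I|/P| < 1 for all α.

*Proof.* By integrality of flows, an integer circulation splits into two in which each arc value and each out-degree is half the original, rounded up or down. Split recursively. The error obeys e′ ≤ e/2 + 1/2, so it stays below 1. ∎

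## 6. Sparse graphs

**Proposition 6.1.** If J is a-sparse, then F_J(T) = O(T).

*Proof.* By Lemma 5.2(3), it suffices to prove

F_J(T) ≤ F_J(⌊T/2⌋) + O(T)

for all T above a constant. Take a T-normal batch 𝒫 in J and shortcut its walks to paths. Let P be the power of two in [2T, 4T).

**Step 1: match actual traffic with steady traffic.** If c_α < q, give α the single window [1,P]. Otherwise give it dyadic windows of equal length, chosen so that λ_α = c_α|I|/P lies in [q, 2q).

Apply Lemmas 3.1 and 5.3. Call the travellers' traversals *actual*, and call the arcs of z(t) the *ideal* traversals at time t. In each window of each arc, match as many actual traversals to ideal ones as possible. There are at most 2q matched pairs per window.

An arc with c_α < q has no unmatched traversals. Any other arc has c_α/λ_α windows. So the number of unmatched traversals at a cluster v is at most

$$\frac P{100}+\sum_{\alpha\ni v,\ c_\alpha\ge q}\frac{c_\alpha}{\lambda_\alpha}\big(\sqrt{\lambda_\alpha}+1\big)\le\frac P{100}+\frac{2T}{\sqrt q}\le0.06\,T.\tag{4}$$

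**Step 2: keep the number of tokens at each cluster constant.** We first describe a process on J, and implement it in G afterwards. At each time t ∈ [1,P], make three kinds of moves:

- every actual traversal, made by its traveller;
- the reverse of every actual traversal;
- every ideal traversal.

The first two kinds cancel, and z(t) is a circulation. So the number of tokens at each cluster does not change. We now say which tokens make the last two kinds of moves.

A matched pair on the arc (u,v) calls for one move from v to u and one from u to v, both in the same window. If their times coincide, omit both. Otherwise one *shuttle* token makes both moves, and so is home again by the end of the window. It suffices to place 2q shuttles at each end of each arc.

All remaining moves are made by arbitrary *helper* tokens. There is one such move per unmatched traversal.

Let d(v) be the degree of v in J. Add helpers so that the total number of tokens at v is

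(4K+5)m(v) + 8q·d(v).

At most 8q·d(v) shuttles are ever at v. By (2), at least K+1 helpers are therefore always present. At most K+1 need to leave at one time, so the process is well defined.

**Step 3: implement the process in G.** By sparsity and Hall's theorem, assign each edge of J to one of its ends so that each cluster receives at most a edges.

Give v a *pool* of vertices of G. It consists of (4K+5)m(v) vertices of cluster v and, for each edge at v, another 8q vertices in the cluster to which that edge is assigned. Each cluster supplies at most 16qa vertices for edges. By the choice of M, the pools can be taken disjoint.

Store the tokens at v in the pool of v, with the travellers initially inside cluster v itself. At each time, arriving tokens take the pool vertices vacated by departing ones, and all other tokens stay put.

A move from u to v now follows a walk of length at most 3 in J, since pool vertices lie in the pool's cluster or a neighbour. At one time, a cluster is an end of at most 2K+2 moves, and it holds at most 16qa vertices of other pools. So each time step realizes a batch of size O(1) and moves O(1) vertices per cluster. By (R1) and Lemma 5.2, it takes O(1) steps in G. The permutation σ produced by the whole period thus satisfies ‖σ‖ = O(T).

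**Step 4: identify what remains.** Call a token *active* if it ever moves. At most 2T active tokens start in each pool, and active tokens always occupy the same set of vertices.

Every shuttle ends in its original pool. By periodicity, each pool ends with as many active travellers as it had initially. So we can permute the active tokens within each pool to put every shuttle on its original vertex, and the travellers on vertices originally held by travellers. Call this permutation β.

Write β as a product of two involutions that act on the same vertices and preserve the pools. Two vertices in the pool of v are joined by a walk of length at most 2 through v. These walks have degree O(T), so Lemma 4.2 gives ‖β‖ = O(T).

Now βσ realizes 𝒜 + ℋ. Here ℋ consists of the active helpers' walks, extended by at most one arc at each end to reach the clusters where they are stored. The batch 𝒜 + ℋ is balanced and fits, because it comes from a permutation with one token per walk. Since 𝒜 is balanced, so is ℋ.

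The length of ℋ is at most P+2. By (4), its degree is at most

2(0.06T) + 32qa ≤ ⌊T/2⌋.

Using (3), (R1), (R2) and Lemma 5.2(2), we conclude that

cost(𝒫) ≤ ‖βσ‖ + cost(ℋ) + O(T) ≤ F_J(⌊T/2⌋) + O(T). ∎

## 7. Arbitrary graphs

**Proposition 7.1.** F_H(T) = O(T log 2T).

*Proof.* We may assume T ≥ K. Take a T-normal batch of paths, and time it by Lemma 3.1 with P the power of two in [2T, 4T). For each dyadic interval I ⊆ [1,P], the batch 𝒜_I has size at most K|I|.

View the traversal counts of 𝒜_I as weights on a bipartite graph of tails and heads. Make the support a forest while preserving all in-degrees and out-degrees. The resulting arcs lie in a 2-sparse subgraph of H. Reverse them, discard directed cycles, and decompose the rest into paths from vertices of surplus to vertices of deficit. Cut these paths by Lemma 5.2(1), and call the result ℬ_I.

Then 𝒜_I + ℬ_I is balanced. The batch ℬ_I has size O(|I|) and, by (2), width at most 3K+5. For I = [1,P] it is empty. Put f(I) = cost(𝒜_I + ℬ_I).

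Let I have halves I₁ and I₂. Set 𝒬 = ℬ_{I₁} + ℬ_{I₂} and 𝒯 = ℬ_I + 𝒬⁻¹. The batch 𝒯 is balanced and lies in a 6-sparse graph. Its cost is O(|I|) by Proposition 6.1 and Lemma 5.2(2). Moreover,

$$(\mathcal A_{I_1}+\mathcal B_{I_1})+(\mathcal A_{I_2}+\mathcal B_{I_2})+\mathcal T=(\mathcal A_{I_1}+\mathcal A_{I_2}+\mathcal B_I)+(\mathcal Q+\mathcal Q^{-1}).$$

This batch fits, since its width is at most 7(3K+5) ≤ M. The last bracket has cost O(|I|). Also, 𝒜_{I₁} + 𝒜_{I₂} is 𝒜_I with each walk cut at most once. So (R2) and (R3) give

f(I) ≤ f(I₁) + f(I₂) + O(|I|).

Intervals of length one have f(I) = O(1) by Lemma 5.2. Hence cost(𝒜) = O(P log P), and (3) finishes the proof. ∎

For sharper bounds we apply this proposition only to short stretches of time.

**Lemma 7.2.** Let a T-normal batch 𝒫 have a timetable of period p in which each 𝒜_t has size at most L, where pL = O(T). For t = 1,…,p, let B_t be a multiset of arcs of a subgraph J. Suppose that:

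- B_t has degree at most L;
- B_t together with the traversals of 𝒜_t forms a circulation;
- Σ_t B_t has degree at most T′, where T′ = Θ(T).

Then cost(𝒫) ≤ F_J(T′) + O(T log 2L).

*Proof.* At each v, the out-degree of B_t minus its in-degree is μ_t(v) − μ_{t−1}(v). Discard cycles, decompose B_t into paths, and cut them to length at most 2L by Lemma 5.2(1). At most max{0, μ_t(v) − μ_{t−1}(v)} + 1 pieces start at v.

Keep (3K+5)m(v) tokens in each cluster v, consisting of the travellers and of helpers. By (2), there are enough helpers to send one along each piece at time t. Arriving tokens take vacated vertices.

Each time step realizes a balanced batch of size at most 2L. It takes O(L log 2L) steps by Proposition 7.1 and Lemma 5.2(2). The whole period realizes 𝒜 + ℋ, where ℋ is the batch of helpers' walks. This batch is balanced and lies in J. It has degree at most T′ and length at most 2pL. Apply (3), (R1), (R2) and Lemma 5.2(2). ∎

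### Bounded degree

**Proposition 7.3.** F_H(T) = O(T log 2Δ).

*Proof.* By Lemma 4.1, the maximum degree of H is at most some D with 1 ≤ D = O(Δ²). Let ℓ be the power of two in [qD, 2qD). If T ≤ ℓ + K, use Proposition 7.1.

Otherwise take a T-normal batch of paths, and let P be the power of two in [2T, 4T). Apply Lemmas 3.1 and 5.3, giving all arcs the same dyadic windows of length ℓ. Replacing each time τ by ⌈τ/ℓ⌉ gives a timetable of period p = P/ℓ.

For the t-th window I, let B_t contain z_α(I) − N_α(I) copies of each arc α. A negative number means copies of the reverse arc. This completes 𝒜_t to a circulation, and we may take L = (K+2)ℓ.

At most 2D arcs meet any cluster. By Cauchy–Schwarz, the degree of ΣB_t is at most

$$\frac P{100}+\frac P\ell\big(\sqrt{D\ell}+2D\big)\le0.03P\le\lfloor T/2\rfloor .$$

Lemma 7.2 with J = H gives F_H(T) ≤ F_H(⌊T/2⌋) + O(T log 2Δ). Summing the geometric series proves the claim. ∎

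### The doubly logarithmic bound

We use the following form of the Kadison–Singer theorem. For Hermitian matrices A_i of rank at most one, there are signs with

$$\Big\|\sum_i\pm A_i\Big\|\le13\,\Big\|\sum_iA_i^2\Big\|^{1/2}\tag{5}$$

in operator norm. Existence was proved by Kyng, Luh and Song [13], building on Marcus, Spielman and Srivastava. Ezeunala and Jiang [6] find such signs in polynomial time for rational input. Sparsifying by repeated halving is a known technique (see [9]). We need its output to be sparse on every vertex subset.

**Lemma 7.4.** Take a batch in H of degree at most T. For U ⊆ V(H), let c(∂U) count the traversals entering or leaving U. One can find an a-sparse spanning subgraph J of H, with edge weights ω, such that c(∂U)/2 ≤ ω(∂U) ≤ 2c(∂U) for all U.

*Proof.* Regard the traversals as edges of an undirected multigraph with Laplacian Λ, and work in the range of Λ. For e = uv put y_e = Λ^{−1/2}(1_u − 1_v). Then Σ y_e y_eᵀ is the identity. The number |y_e|² is the effective resistance of e, so it is at least 1/T.

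Start with all weights ω_e = 1, and put δ = 10⁻⁵. Take θ = δ2^{−j} for j = ⌈log₂T⌉,…,1,0 in turn. In round θ, apply (5) to the matrices ω_e y_e y_eᵀ of the surviving edges with ω_e|y_e|² ≤ θ. Double the weights of the edges signed plus, and delete those signed minus.

As long as Σ ω_e y_e y_eᵀ has norm at most 2, a round changes it by at most 13√(2θ). These changes sum to less than 1/4. So its eigenvalues stay in [3/4, 5/4], which gives the cut bounds.

By induction, all survivors of round θ have ω_e|y_e|² > θ. The vectors of the edges inside a set S span a space of dimension at most |S|. Taking the trace on that space shows that at most 2|S|/δ ≤ a|S| of them survive the last round. The slack in these bounds allows the vectors to be rounded to polynomially many bits. ∎

**Proposition 7.5.** If T = O(n), then F_H(T) = O(T log log n).

*Proof.* Put ℓ = ⌈log₂(2nT)⌉. If T ≤ ℓ, use Proposition 7.1. Otherwise put p = ⌈2T/ℓ⌉. Take a T-normal batch of paths, and obtain J from Lemma 7.4.

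For X ⊆ V(H), call a traversal *X-crossing* if it touches X or joins different components of J − X. Every edge of J that leaves such a component U ends in X. So the number of X-crossing traversals is at most

$$T|X|+\tfrac12\sum_Uc(\partial U)\le T|X|+\sum_U\omega(\partial U)\le T|X|+\sum_{x\in X}\omega(\partial\{x\})\le3T|X|.$$

*Random shifts.* Give each path an independent uniform shift s ∈ {0,…,pℓ−1}. Put its i-th traversal in window number ⌈(s+i)/ℓ⌉. We claim that, with probability at least 1/2, the following holds.

(∗) For all X and t, at most 9ℓ|X| paths have an X-crossing traversal in a window congruent to t mod p.

For empty X there are no crossing traversals. Otherwise the count is a sum of independent indicators with mean at most 3T|X|/p ≤ 1.5ℓ|X|. By the Chernoff bound, it exceeds 9ℓ|X| with probability at most 2^{−9ℓ|X|}. A union bound over t and X proves the claim.

*The timetable.* Call a window *full* for a path if it contains ℓ traversals of that path. By (∗) with |X| = 1, each cluster is the head of at most 9ℓ traversals in windows of a given residue. By Hall's theorem, we can select one traversal from each full window of each path so that, for each residue, a cluster is the head of at most 9 selected traversals.

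Cut each path after its selected traversals. Give time t to the piece that ends at the selection in window t. Give the final piece, if there is one, the next time. A path with no full window gets the number of its last window as its time.

Since 9 ≤ 3K, this is a timetable of period p. A piece with time t lies in windows t−1 and t. Each path has at most two pieces whose times have the same residue. By (∗), at most 36ℓ|X| walks of 𝒜_t contain an X-crossing traversal. In particular, 𝒜_t has size at most L = 72ℓ.

*Return flows in J.* Give each vertex of J capacity 36ℓ, and leave its edges uncapacitated. For each of the r walks of 𝒜_t, add a unit arc from a source to the walk's end, and a unit arc from the walk's start to a sink.

Consider a finite cut, and let X be the set of vertices it removes. A walk with no X-crossing traversal has both ends in one component of J − X. So one of its two unit arcs is in the cut. The cut therefore has capacity at least

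36ℓ|X| + (r − 36ℓ|X|) = r.

An integral maximum flow thus gives a multiset B_t of arcs of J, of degree at most L, that completes 𝒜_t to a circulation.

Apply Lemma 7.2 with T′ = pL, and bound F_J(T′) by Proposition 6.1. The cost is O(T log ℓ) = O(T log log n). ∎

## 8. Proofs of the main statements

**Theorem 1.** Use Lemma 2.2 and inequality (1). For (a), the graph H is a minor of G and hence a-sparse, so Proposition 6.1 applies. Part (b) follows from Propositions 7.1 and 7.3. Part (c) follows from Proposition 7.5, because the load of a system of paths is at most n.

All the arguments are constructive. The rules (R1)–(R3) convert schedules explicitly. Propositions 6.1 and 7.3 each make one recursive call with T halved, and Proposition 7.1 solves O(T) sparse instances. Lemma 5.2(3) is used only for bounded T. In Proposition 7.5 we need not test (∗). We test the size bound, compute the selections and flows, and resample if any of these fails. The expected running time is therefore polynomial. ∎

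**Corollary 3.** Find the least T for which the LP of Lemma 2.1 is feasible. Then T ≤ OPT + 1 ≤ 2·OPT. Round the solution and apply Theorem 1.

If no target is another agent's start, the permutation that exchanges each start with its target is an involution with paths of load O(T). Theorem 2 applies to it. Finally, every step on a tree is a matching step. ∎

**Corollary 4.** These graphs are planar, and forbidding swaps cannot decrease the optimum. Split each time step of our schedule into its swaps and its other moves. It then suffices to simulate a matching step by O(1) swap-free steps.

For 3-connected planar cubic graphs, this simulation is proved in [17]. For polyominoes, every permutation of the union of two distinct overlapping 2×2 squares takes O(1) swap-free steps [7]. Each such union meets only O(1) others. So the swaps of a matching can be performed in O(1) groups. ∎

**Corollary 5.** Route a uniformly random permutation π using at most rt(G) matching steps. Let Q_uv be the shortcut trajectory of the token from u, conditioned on π(u) = v. This shows Φ(G) ≤ rt(G) + 1.

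Conversely, every permutation is a product of two involutions. For each involution, send every token through a uniformly random intermediate vertex, as in [22], using the paths Q_uv. After shortcutting, the hypothesis of Lemma 2.1 holds with T = 2Φ(G). Theorem 2 then gives rt(G) = O(Φ(G)).

For a regular graph, the lazy random walk of length r = ⌈2γ⁻¹ ln(2n)⌉ goes from any u to any v with probability at least 1/(2n). Let Q_uv be this walk, conditioned on its ends and shortcut to a path. The uniform distribution is stationary, so (1/n) Σ_{u,v} Pr[x ∈ Q_uv] ≤ 2(r+1). Hence Φ(G) = O(γ⁻¹ log n). ∎
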